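# The operator product expansion converges non-perturbatively in $P(\phi)_2$ quantum field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the operator product expansion converges in the Euclidean $P(\phi)_2$ models, for every interaction polynomial bounded below and at every coupling strength. In a renormalisation scheme attached to a disc of arbitrary size, the expansion of any product of composite fields in that disc converges absolutely, at the same geometric rate as in a conformal theory. The coefficients are state independent, have Wilson's short-distance behaviour, are associative, are real analytic in the couplings, and satisfy an exact flow equation of Holland–Hollands type. The main step is a state–operator correspondence without conformal symmetry, derived from a monotonicity formula.

## 1. Introduction

Wilson's operator product expansion (OPE) [Wi] reads
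$$\langle O_{A_1}(z_1)\cdots O_{A_n}(z_n)\rangle=\sum_B\mathcal C^B_{A_1\dots A_n}(z)\,\langle O_B(0)\rangle ,$$
with coefficients that do not depend on the state. It has been proposed as the definition of a quantum field theory [HW, FH]: the coefficients contain the dynamics, and a state is a list of one-point functions. For these data to give the correlation functions, the series should converge at the actual value of the coupling.

**Previous results.**

- *Perturbation theory.* The OPE is asymptotic order by order [Zi]. In $\phi^4_4$ it converges at each fixed loop order [HK, HHK], obeys a flow equation in the coupling [HH1], and is associative [HH2]. Fröb and Holland [FH] obtained the asymptotic expansion, the flow equation and associativity for Yang–Mills theory. All these statements concern formal power series.
- *Conformal theories.* The OPE converges [Ma]. The state–operator correspondence gives a short argument and a geometric rate [PRER].
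- *Non-conformal theories at finite coupling.* Bostelmann [Bo] derived an asymptotic OPE from a phase-space assumption. In the sine-Gordon model, leading OPE terms for derivative fields were found in [KVW], and composite fields and their products were constructed in [GP].

I know of no earlier proof of convergence of the full OPE in an interacting non-conformal theory at finite coupling. A recent account [AFH, footnote 3] says: "In a theory with a mass scale, the state-operator correspondence is missing and, with it, any general statement about the convergence of the OPE."

**What is new.** We prove both the correspondence and convergence for all $P(\phi)_2$ models. No small parameter, mass gap or integrability is used. Theorems 2 and 3 are non-perturbative counterparts, for these models, of the existence, convergence, associativity and flow-equation theorems listed above.

**Method.** A state defines a wave function on each circle around the origin. If its one-point functions vanish up to dimension $D$, this wave function decays quickly at very small radii. Nelson's stability bound makes the radial Hamiltonian almost monotone in the radius, and therefore makes the decay rate almost monotone too. Fast decay at small radii thus forces fast decay at all radii, including those where the coupling is strong.

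This adapts the log-convexity and frequency-function method of unique continuation, due to Agmon–Nirenberg and Almgren [AN, GL]. Hilbert spaces on circles follow Segal's picture, developed for $P(\phi)_2$ in [Pi, Li]. The final expansion in an orthonormal basis is the argument familiar from conformal field theory.

**Scope.** Convergence depends on the renormalisation scheme even for free fields, since one can add huge multiples of the identity to the $O_B$. Our scheme depends on a freely chosen radius $R$, which separates the expanded fields from any spectator fields. We do not claim that one scheme serves all radii. The results are two-dimensional and do not cover non-perturbative Yang–Mills theory.

## 2. Setting and results

### The model

Let $\phi$ be the centred Gaussian field on the unit disc with covariance $-\log|z-z'|$. Expectations $\mathbb E$ and Wick products refer to it. It has the Markov property: given the field outside a smaller disc, the field inside is the harmonic extension of the boundary values plus an independent Dirichlet free field.

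Let $P$ be a real polynomial of even degree $p\ge2$ with positive leading coefficient. It includes the mass term. Put
$$U(\Lambda)=\int_\Lambda{:}P(\phi){:}\,d^2z .$$
Write $\mathbb D_r(z)$ for the disc of radius $r$ about $z$, and $\mathbb D_r=\mathbb D_r(0)$. We work in $\mathbb D_R$, where $R=e^{-s_0}$ and $s_0\ge p$. This is only a choice of the unit of length. Rescaling multiplies $P$ by a positive constant and changes its lower coefficients, so discs of every physical size are covered.

On a circle, $\phi(z+e^{-s+i\theta})=\varphi_s(\theta;X^z(s))$, where
$$\varphi_s(\theta;x)=\sqrt s\,x_0+\sum_{n\ge1}n^{-1/2}(x_n\cos n\theta+x_{-n}\sin n\theta).$$
For fixed $z$, the $X^z_j$ ($j\in\mathbb Z$) are independent Gaussian Markov processes of variance one. Their correlations at times $s\le t$ are $\sqrt{s/t}$ for $j=0$ and $e^{-|j|(t-s)}$ otherwise. We write $X=X^0$.

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^{\mathbb Z}$ and $\mathcal H=L^2(\gamma)$, with norm $\|\cdot\|$. Let $(e_B)$ be the orthonormal Hermite basis, indexed by finitely supported sequences $B=(B_j)_{j\in\mathbb Z}$ of non-negative integers. Put
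$$n_B=\sum_jB_j,\qquad d_B=\sum_j|j|B_j,\qquad m_B(s)=s^{B_0/2}e^{sd_B}e_B .$$
Up to a constant factor, $m_B(s)$ is the Wick monomial
$${:}\phi^{B_0}\prod_{n\ge1}(\operatorname{Re}\partial_z^n\phi)^{B_n}(\operatorname{Im}\partial_z^n\phi)^{B_{-n}}{:}$$
of the harmonic extension, evaluated at the centre. So $B$ labels all monomials in $\phi$ and its derivatives, modulo the field equation. The monomial has $n_B$ fields and $d_B$ derivatives.

Since $\phi$ has scaling dimension zero, infinitely many monomials have the same $d_B$. To order them, fix $0<\alpha\le1$ and $0<\kappa\le 1/(2p)$, and define the *dimension*
$$[B]=d_B+w(n_B),\qquad w(x)=\kappa x^\alpha .$$
The case $\alpha=1$ is an engineering dimension with $[\phi]=\kappa$. Only finitely many $B$ have $[B]<D$. The function $w$ is increasing and subadditive, and
$$w(n+p)\le w(n)+\tfrac12 .\tag{1}$$

### Fields, products and states

For $p\le s\le t$ define the transfer operator of an annulus by
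$$(T(s,t)f)(X(s))=\mathbb E\big[f(X(t))\,e^{-U(\mathbb D_{e^{-s}}\setminus\mathbb D_{e^{-t}})}\,\big|\,X(s)\big].$$
The Markov property gives $T(s,t)T(t,t')=T(s,t')$.

A *local field* is a family $O(s)\in\bigcap_{q<\infty}L^q(\gamma)$, $s\ge p$, with $O(s)=T(s,t)O(t)$. Thus $O(s)$ is the functional integral over a disc with the field inserted at its centre. In Section 5 we construct the renormalised monomials
$$\Psi_B(s)=\lim_{t\to\infty}T(s,t)\big(m_B(t)+\text{counterterms}\big).$$
The counterterms have orders $1,\dots,\lfloor d_B/2\rfloor$ in $P$. For $d_B=0$ there are none, and one gets the usual Wick powers (Lemma 4).

Let $\mathcal F$ be the span of all $\Psi_B$, and $\mathcal F_D$ the span of those with $[B]<D$. A *scheme* is a basis $(O_B)$ of $\mathcal F$ such that $\{O_B:[B]<D\}$ spans $\mathcal F_D$ for every $D$.

Given distinct points $z_i\in\mathbb D_r$, with $r=e^{-s}\le R$, choose $\rho=e^{-t}$ so that the closed discs $\overline{\mathbb D_\rho(z_i)}$ are disjoint and lie in $\mathbb D_r$. Define a vector in $\mathcal H$ by
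$$v_r\big(O_1(z_1)\cdots O_n(z_n)\big)=\mathbb E\Big[\prod_iO_i(t)(X^{z_i}(t))\;e^{-U(\mathbb D_r\setminus\bigcup_i\mathbb D_\rho(z_i))}\,\Big|\,X(s)\Big].\tag{2}$$
By the Markov property it does not depend on $\rho$, and $v_R=T(s_0,s)v_r$.

A *state* in $\mathbb D_R$ is given by a boundary weight $\Phi\in\mathcal H$. Its correlation functions are
$$\langle O_1(z_1)\cdots O_n(z_n)\rangle_\Phi=\big\langle\Phi,\,v_R(O_1(z_1)\cdots O_n(z_n))\big\rangle .$$
This is the Gibbs property, with everything outside the disc absorbed into $\Phi$. Neither positivity nor normalisation is required. The Appendix checks that this covers the infinite-volume limits of the periodic $P(\phi)_2$ measures, with arbitrary composite spectator fields outside $\overline{\mathbb D_R}$.

### Results

Let $\Pi_D$ be the orthogonal projection onto $\{O(s_0):O\in\mathcal F_D\}$. Rates are stated for $\alpha<1$. For $\alpha=1$ everything holds with the exponents in (3) and (4) replaced by $cD/\log D$, for some $c>0$.

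**Theorem 1 (state–operator correspondence).** The map $O\mapsto O(s_0)$ from $\mathcal F$ to $\mathcal H$ is injective and has dense range. For $r=e^{-s}<R$, $\varepsilon>0$ and all sufficiently large $D$,
$$\|(1-\Pi_D)T(s_0,s)\|\le(r/R)^{(1-\varepsilon)D}.\tag{3}$$

By Gram–Schmidt there is therefore a scheme in which the $O_B(s_0)$ form an orthonormal basis of $\mathcal H$. We call it a *scheme of radius $R$*. For $A=(A_1,\dots,A_n)$ put $[A]=\sum_i[A_i]$ and
$$\mathcal C^B_A(z)=\big\langle O_B(s_0),\,v_R(O_{A_1}(z_1)\cdots O_{A_n}(z_n))\big\rangle .$$
These coefficients involve no state. We extend them multilinearly to arbitrary fields in the lower indices.

**Theorem 2 (convergent OPE).** Let $z_1,\dots,z_n\in\mathbb D_R$ be distinct.

(a) *Convergence.* In every state,
$$\langle O_{A_1}(z_1)\cdots O_{A_n}(z_n)\rangle_\Phi=\sum_B\mathcal C^B_A(z)\langle O_B(0)\rangle_\Phi .$$
If $\max_i|z_i|<r<R$, there is a constant $c$, independent of $\Phi$ and $D$, such that
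$$\sum_{[B]\ge D}\big|\mathcal C^B_A(z)\langle O_B(0)\rangle_\Phi\big|\le c\,\|\Phi\|\,(r/R)^D\qquad(D\ge2).\tag{4}$$

(b) *Short distances.* For every $\varepsilon>0$, $\mathcal C^B_A(\tau z)=O(\tau^{[B]-[A]-\varepsilon})$ as $\tau\to0$. The left side of (4) at the points $\tau z$ is $O(\tau^{D-[A]-\varepsilon})$.

(c) *Associativity.* Suppose $\max_{i<k}|z_i-z_k|<R'<\min_{j>k}|z_j-z_k|$ and $R'<R-|z_k|$. Then
$$\mathcal C^B_{A_1\dots A_n}(z)=\sum_E\mathcal C^E_{A_1\dots A_k}(z_1-z_k,\dots,0)\;\mathcal C^B_{E\,A_{k+1}\dots A_n}(z_k,\dots,z_n).$$
The index $E$ refers to a scheme of radius $R'$, and the sum converges absolutely.

(d) *States.* A state is determined by its one-point functions at the origin.

For the last theorem, let $Q$ be a real polynomial of degree at most $p$, and let $\mathcal I={:}Q(\phi){:}\in\mathcal F$. Put
$$M^E_B(\rho)=\int_{\rho<|y|<R}\mathcal C^E_{\mathcal I B}(y,0)\,d^2y,\qquad \Lambda_\rho=\mathbb D_R\setminus\bigcup_k\overline{\mathbb D_\rho(z_k)} .$$
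Write $A(k\to E)$ for $A$ with $A_k$ replaced by $E$.

**Theorem 3 (dependence on the couplings).**

(a) The scheme of radius $R$ can be chosen so that every $\mathcal C^B_A(z)$ is real analytic in the coefficients of $P$, wherever the leading coefficient is positive.

(b) For $[E]>[B]$ the limit $M^E_B=\lim_{\rho\to0}M^E_B(\rho)$ exists. Along a line $P+gQ$ in the region of (a), the scheme of radius $R$ can be chosen so that
$$\begin{aligned}\partial_g\mathcal C^B_A={}&\lim_{\rho\to0}\Big[-\int_{\Lambda_\rho}\mathcal C^B_{\mathcal IA}(y,z)\,d^2y+\sum_k\sum_{[E]\le[A_k]}M^E_{A_k}(\rho)\,\mathcal C^B_{A(k\to E)}\Big]+\sum_{[E]<[B]}M^B_E\,\mathcal C^E_A\\&+\sum_k\sum_{[E]<[A_k]}M^{A_k}_E\,\mathcal C^B_{A(k\to E)}-\sum_{[E]>[B]}M^E_B\,\mathcal C^E_A .\end{aligned}\tag{5}$$
The last sum converges absolutely.

By (a), the phase transition of $\phi^4_2$ [GJS] is carried entirely by the one-point functions. This is the separation of ultraviolet and infrared data expected in [Za].

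The first line of (5) is the Holland–Hollands equation [HH1, FH] with infrared cutoff $R$. The second line is the infinitesimal change of scheme $\delta O_B=\sum_{[E]<[B]}M^B_EO_E$, which keeps the basis orthonormal. We do not address uniqueness of solutions of (5).

## 3. The radial Hamiltonian

Constants $c$ may change from line to line and never depend on $s$ or $t$ unless stated. Let $\pi_n$ be the projection onto the $n$-th Wiener chaos. "Degree at most $k$" means lying in the chaoses of order at most $k$. We use the following standard facts [Si, GJ, Ja].

**(G1) Hypercontractivity.** If two Gaussian families have maximal correlation $\varrho$, conditional expectation from one to the other is a contraction $L^a\to L^b$ when $\varrho^2\le(a-1)/(b-1)$. If $Y$ has degree at most $k$ and $q\ge2$, then $\|Y\|_q\le q^{k/2}\|Y\|_2$. Each $\pi_n$ is bounded on $L^q$ for $1<q<\infty$.

**(G2) Products.** If $Y$ has degree at most $p$, then $\pi_kY\pi_n=0$ for $|k-n|>p$, and $\|Y\pi_n\|\le c(n+1)^{p/2}\|Y\|_2$.

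**(G3) Nelson's lemma.** Let $Y$ and $Y_M$ have degree at most $p$, with $Y_M\ge-c(\log M)^{p/2}$ and $\|Y-Y_M\|_2\le cM^{-1/4}$ for all $M\ge2$. Then $\mathbb Ee^{-\vartheta Y}$ is bounded in terms of $c$, $p$ and an upper bound for $\vartheta\ge0$. Its standard application gives $\sup_{\Lambda\subset\mathbb D_{1/2}}\|e^{-U(\Lambda)}\|_q<\infty$ for all $q<\infty$.

**(G4) Logarithmic Sobolev bound** [Gr]. With $\mathsf N=\sum_n n\pi_n$, one has $\mathsf N+F\ge-\frac12\log\int e^{-2F}d\gamma$ as forms.

Computing the variance also gives $\|U(\Lambda)\|_q\le c_qt^{p/2}e^{-2t}$ whenever $\Lambda$ lies in a disc of radius $e^{-t}$, $t\ge p$.

Put
$$W_s=\int_0^{2\pi}{:}P(\varphi_s(\theta)){:}\,d\theta,\qquad V_s=e^{-2s}W_s .$$
Then $\|W_s\|\le cs^{p/2}$, and the interaction in the annulus between $s$ and $t$ is $\int_s^tV_\sigma(X(\sigma))\,d\sigma$. Define $\mathsf N_0e_B=B_0e_B$ and
$$H_0(s)e_B=h_B(s)e_B,\qquad h_B(s)=d_B+\frac{B_0}{2s},\qquad H(s)=H_0(s)+V_s .$$
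Note that $H_0(s)\ge\mathsf N/(2s)$. The free transfer operator is $T_0(s,t)=\exp(-\int_s^tH_0)$, and $T_0(s,t)m_B(t)=m_B(s)$.

We need three elementary facts about $T$.

First, $X(s)$ and $X(t)$ have maximal correlation $\varrho=\sqrt{s/t}$. By (G1) and Hölder, $\|f(X(s))f'(X(t))\|_{2/(1+\varrho)}\le\|f\|\|f'\|$. Hence, for any random variable $Y$,
$$\big\|f\mapsto\mathbb E[Yf(X(t))\mid X(s)]\big\|_{\mathcal H\to\mathcal H}\le\|Y\|_{2/(1-\varrho)} .\tag{6}$$
In particular $T(s,t)$ is bounded.

Second, $|Tf|\le(T_0|f|^{3/2})^{2/3}\,\mathbb E[e^{-3U}\mid X(s)]^{1/3}$. By (G1), $T_0(s,4qs)$ is a contraction $L^{4/3}\to L^{4q/3}$. With (G3) this gives
$$\|T(s,4qs)f\|_q\le c_q\|f\|\qquad(q\ge2).\tag{7}$$

Third, the identity $e^{-\int_s^tV}=1-\int_s^te^{-\int_s^\sigma V}V_\sigma\,d\sigma$ and the Markov property give
$$T(s,t)m_B(t)=m_B(s)-\int_s^tT(s,\sigma)V_\sigma m_B(\sigma)\,d\sigma .\tag{8}$$

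**Lemma 1 (stability).** Let $s\ge p$, $|b|\le1$ and $Y=W_s+b\,\partial_sW_s$. Then $\int\exp(-\vartheta s^{-p/2}Y)\,d\gamma$ is bounded uniformly in $s$, $b$ and bounded $\vartheta\ge0$. For $\eta>0$ and $0\le\lambda\le5$,
$$\eta e^{-s}H_0(s)+\lambda e^{-2s}Y\ge-c_\eta e^{-s}.\tag{9}$$

*Proof.* Let $\bar\varphi=\sqrt s\,x_0$, the angular mean of $\varphi_s$. Then
$$\partial_sW_s=\frac1{2s}\int{:}\bar\varphi P'(\varphi_s){:}\,d\theta=\int\Big(\frac{\bar\varphi}{2s}{:}P'(\varphi_s){:}-\frac12{:}P''(\varphi_s){:}\Big)d\theta .$$
Let $Y_M$ be obtained by keeping only the modes $|j|\le M$. The truncated field $\varphi$ has variance $v\le cs\log M$. Expand the Wick products. The part of degree $p$ is a positive constant times
$$\int\Big(\varphi^p+\frac{bp}{2s}\bar\varphi\varphi^{p-1}\Big)d\theta\ge\frac12\int\varphi^p\,d\theta ,$$
by Hölder and $s\ge p$. The remaining terms are bounded by $c\sum_{k<p}v^{(p-k)/2}\|\varphi\|_{L^p(d\theta)}^k$. Young's inequality gives $Y_M\ge-c(s\log M)^{p/2}$.

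Let $G=s+\sum_n n^{-1}\cos n\theta$ be the covariance of $\varphi_s$, and $G_M$ its truncation. Since $\partial_sW_s=\mathsf N_0W_s/(2s)$,
$$\|Y-Y_M\|^2\le c\sum_{k\le p}\int|G^k-G_M^k|\,d\theta\le cs^pM^{-1/2}.$$
So (G3) applies to $s^{-p/2}Y$ with uniform constants.

The left side of (9) is at least $\frac{\eta e^{-s}}{2s}(\mathsf N+\vartheta s^{-p/2}Y)$, where $\vartheta=2\lambda\eta^{-1}s^{1+p/2}e^{-s}$ is bounded. Now apply (G4). ∎

By Lemma 1 and [RS, Theorem X.58], $H(s)$ is essentially self-adjoint on $C^\infty(H_0(s))\cap D(V_s)$. Its semigroup is given by the Feynman–Kac formula [Si]. By (G2), $V_s$ is bounded relative to a power of $H_0(s)$. So the span of the $e_B$ is a common core for all $H(s)$, and form inequalities can be checked there.

## 4. The monotonicity formula

For $\Phi\in\mathcal H$ let $u(s)=T(s_0,s)^*\Phi$. This is the boundary weight of the same state on the circle of radius $e^{-s}$. Define its mean decay rate, or *frequency*, by
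$$\mathcal N(s,t)=\frac1{t-s}\log\frac{\|u(s)\|}{\|u(t)\|}.$$

**Proposition 2.**

(a) $\|T(s,t)\|\le c$ for all $p\le s\le t$.

(b) If $\Phi\ne0$, then $u$ never vanishes. For $0<\eta\le1$ and $s_0\le s_1<s_2\le s_3<s_4$,
$$\mathcal N(s_3,s_4)\le(1+\eta)\,\mathcal N(s_1,s_2)+c_\eta ,\tag{10}$$
with $c_\eta$ independent of $\Phi$ and of the $s_i$.

(c) Each $T(s,t)$ is injective.

*Proof. Step 1: form inequalities.* By (9), $H(s)\ge-ce^{-s}$. Put $a(s)=1+\eta e^{-s}$. On the common core, (9) gives
$$-\partial_s(aH)=\eta e^{-s}H_0+\frac{a\mathsf N_0}{2s^2}+e^{-2s}\big[(2a+\eta e^{-s})W_s-a\,\partial_sW_s\big]\ge-c_\eta e^{-s},$$
$$e^{-4s}\partial_s(e^{4s}H)=4H_0-\frac{\mathsf N_0}{2s^2}+e^{-2s}\big[2W_s+\partial_sW_s\big]\ge-ce^{-s}.$$
Therefore, as closed forms,
$$a(s)H(s)+c_\eta e^{-s}\ \text{ is non-increasing in } s,\tag{11}$$
$$e^{4s}H(s)+ce^{3s}\ \text{ is non-decreasing in } s.\tag{12}$$

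*Step 2: piecewise constant approximation.* Take a partition $(\sigma_i)$ of $[s,t]$, and put
$$\sigma_i^*=\frac{\sigma_{i+1}-\sigma_i}{\log(\sigma_{i+1}/\sigma_i)}\in(\sigma_i,\sigma_{i+1}),\qquad \tilde T=\prod_ie^{-(\sigma_{i+1}-\sigma_i)H(\sigma_i^*)},$$
with $i$ increasing from left to right. Let $\zeta(\sigma_i)=\sigma_i$, with $\log\zeta$ linear in between. Set $\tilde X_0=X_0\circ\zeta$ and $\tilde X_j=X_j$ for $j\neq0$.

On the $i$-th interval, $\tilde X$ is the Ornstein–Uhlenbeck process with generator $-H_0(\sigma_i^*)$. Hence
$$\tilde Tf=\mathbb E[f(X(t))e^{-\tilde U}\mid X(s)],\qquad \tilde U=\sum_i\int_{\sigma_i}^{\sigma_{i+1}}V_{\sigma_i^*}(\tilde X(\sigma))\,d\sigma .$$
As the mesh tends to zero, $\tilde U$ tends to the annulus interaction $U$ in $L^2$, hence in every $L^q$. By Jensen's inequality and Lemma 1, $e^{-\tilde U}$ stays bounded in every $L^q$. Since
$$|e^{-x}-e^{-y}|\le|x-y|(e^{-x}+e^{-y}),\tag{13}$$
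(6) shows that $\tilde T\to T(s,t)$ in norm. The bound $H(s)\ge-ce^{-s}$ now gives (a). Together with (8), it follows that $T(s,t)\to1$ strongly when $t\downarrow s$ or $s\uparrow t$.

*Step 3: monotonicity.* Let $\tilde u$ evolve from a non-zero vector by the piecewise constant Hamiltonian, in the direction of increasing $\sigma$. On the $i$-th interval put
$$\mathcal N(\sigma)=-\partial_\sigma\log\|\tilde u\|=\langle\tilde u,H(\sigma_i^*)\tilde u\rangle/\|\tilde u\|^2 .$$
By the spectral theorem, $\mathcal N$ is non-increasing within each interval. At the end of an interval $\tilde u$ lies in the domain of $H(\sigma_i^*)$. By (11), the quantity $a(\sigma_i^*)\mathcal N(\sigma)+c_\eta e^{-\sigma_i^*}$ cannot jump upwards there. So this quantity is non-increasing throughout.

Since $1\le a\le1+\eta$ and $\mathcal N\ge-c$, we get $\mathcal N(\sigma')\le(1+\eta)\mathcal N(\sigma)+c_\eta$ for $\sigma<\sigma'$. Averaging gives (10) for $\tilde u$, on partitions containing the $s_i$.

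Let the mesh tend to zero. By Step 2, $u(s_2)\ne0$ for $s_2$ close to $s_0$. The inequality with $s_1=s_0$ and $s_3=s_2$ bounds $\|\tilde u(s_4)\|$ from below uniformly in the mesh. So $u(s_4)\ne0$ for every $s_4$, and (10) passes to the limit.

*Step 4: injectivity.* Run the same argument from $t$ down to $s$, using (12) in place of (11). It gives the analogue of (10) for $\sigma\mapsto T(\sigma,t)f$, with $1+\eta$ replaced by $e^{4(t-s)}$ and a constant depending on $s,t$. If $f\ne0$, then $T(\sigma,t)f\ne0$ for $\sigma$ close to $t$. Hence $T(s,t)f\ne0$. ∎

By (8), the components $u_E=\langle e_E,u\rangle$ are absolutely continuous and satisfy
$$u_E'=-h_Eu_E-\langle V_se_E,u\rangle .\tag{14}$$

## 5. Composite fields

We solve the radial equation to finite order in $P$ and then correct the result exactly. A similar strategy is used for a different flow in [GP].

Fix $B$ and set $\psi^0=m_B$. For $j\ge1$ define the Hermite components of $\psi^j$ by
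$$\psi^j_E(s)=\int_{\sigma_E}^s(s/\sigma)^{E_0/2}e^{(s-\sigma)d_E}\big(V_\sigma\psi^{j-1}(\sigma)\big)_E\,d\sigma ,$$
where $\sigma_E=\infty$ if $d_E>d_B-2j$, and $\sigma_E=p$ otherwise. Componentwise, $\partial_s\psi^j=H_0\psi^j+V\psi^{j-1}$. Put $\psi^{\le J}=\sum_{j\le J}\psi^j$.

**Proposition 3.** The function $\psi^j(s)$ has degree at most $n_B+jp$, and
$$\|\psi^j(s)\|\le cs^ce^{s(d_B-2j)}.\tag{15}$$
For $J\ge\lfloor d_B/2\rfloor$, the limit $\Psi_B(s)=\lim_{t\to\infty}T(s,t)\psi^{\le J}(t)$ exists, is independent of $J$, and is a local field. For all $J\ge0$ and $q<\infty$,
$$\|\Psi_B(s)-\psi^{\le J}(s)\|_q\le cs^ce^{s(d_B-2J-2)}.\tag{16}$$
For each $s$, the vectors $\Psi_B(s)$ are linearly independent.

*Proof.* Argue by induction on $j$. By (G2), $V_\sigma\psi^{j-1}(\sigma)$ has the stated degree and norm at most $c\sigma^ce^{\sigma(d_B-2j)}$. If $d_E>d_B-2j$, then $\sigma\ge s$ and the kernel is at most $e^{(s-\sigma)(d_B-2j+1)}$. Otherwise $\sigma\le s$ and the kernel is at most $s^ce^{(s-\sigma)(d_B-2j)}$. Minkowski's inequality gives (15).

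For any $u(t)=T(s,t)^*\Phi$, (14) gives
$$\partial_t(\psi^{\le J}_Eu_E)=(V\psi^{\le J-1})_Eu_E-\psi^{\le J}_E\langle Ve_E,u\rangle .$$
Integrate in $t$ and sum over $E$. This is justified by Cauchy–Schwarz and (G2). As $\Phi$ is arbitrary,
$$T(s,t)\psi^{\le J}(t)=\psi^{\le J}(s)-\int_s^tT(s,\sigma)V_\sigma\psi^J(\sigma)\,d\sigma .$$
If $2J+2>d_B$, the integral converges as $t\to\infty$ by Proposition 2(a). The limit is independent of $J$ because $\psi^{J+1}(t)\to0$, and it satisfies $\Psi_B(s)=T(s,t)\Psi_B(t)$. This proves (16) for $q=2$ and such $J$. Smaller $J$ follow from (15).

By (7), $\|\Psi_B(s)\|_{2q}\le c\|\Psi_B(8qs)\|$. So the remainder in (16) is $O(e^{8q(d_B+1)s})$ in $L^{2q}$, with an exponent independent of $J$. Interpolating with the $L^2$ bound, its $L^q$ norm decays at any prescribed exponential rate once $J$ is large. Adding back finitely many $\psi^j$ and using (G1) gives (16).

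Finally, take a non-trivial finite combination $O=\sum a_B\Psi_B$, and let $d$ be the largest $d_B$ that occurs. By (16),
$$e^{-td}O(t)=\sum_{d_B=d}a_Bt^{B_0/2}e_B+o(1),$$
which is non-zero for large $t$. Then $O(s)=T(s,t)O(t)\ne0$ by Proposition 2(c). ∎

For a polynomial $Q$, the field $\mathcal I={:}Q(\phi){:}$ is $\lim_tT(s,t){:}Q(\sqrt t\,x_0){:}$. It is a combination of the $\Psi_B$ with $d_B=0$. Its insertions are the kernels of the usual smeared Wick polynomials, as the next lemma shows.

**Lemma 4.** Let $\Lambda\subset\mathbb D_R$ be an open disc with finitely many closed discs removed, and let $\mathbb E_\Lambda$ denote conditioning on the field outside $\Lambda$. For $y\in\Lambda$ and $e^{-t}<\operatorname{dist}(y,\partial\Lambda)$ put
$$\mathcal J(y)=\mathbb E_\Lambda\big[\mathcal I(t)(X^y(t))\,e^{-U(\Lambda\setminus\mathbb D_{e^{-t}}(y))}\big].$$
Then $\mathcal J$ is integrable with values in every $L^q$. For bounded $f$,
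$$\int_\Lambda f\mathcal J=\mathbb E_\Lambda\Big[e^{-U(\Lambda)}\int_\Lambda f\,{:}Q(\phi){:}\Big].$$

*Proof.* $\mathcal J(y)$ does not depend on $t$. By (16) with $J=0$, and by (13),
$$\mathcal J(y)=\mathbb E_\Lambda\big[{:}Q(\sqrt t\,X^y_0(t)){:}\,e^{-U(\Lambda)}\big]+O(e^{-t})$$
in $L^q$, uniformly in $y$. Taking $e^{-t}$ to be half the distance to $\partial\Lambda$ shows that $\|\mathcal J(y)\|_q$ grows at most like a power of the logarithm of that distance. Now fix $t$, integrate over $\operatorname{dist}(y,\partial\Lambda)>e^{-t}$, and let $t\to\infty$. The variable $\sqrt t\,X_0^y(t)$ is the circle average of $\phi$, whose smeared Wick powers converge to those of $\phi$ in every $L^q$. ∎

## 6. Proof of Theorem 1

Throughout this section $\Pi_D\Phi=0$ and $u(s)=T(s_0,s)^*\Phi$. Thus $\langle\Psi_B(s),u(s)\rangle=0$ for all $s$ and all $[B]<D$.

**Lemma 5 (order of vanishing).** For each $n$,
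$$\|\pi_nu(s)\|\le c_{n,D}\,e^{s(w(n)-D)}\|\Phi\| .$$

*Proof.* Let $\|\Phi\|=1$. Suppose the bound holds for all $n$ with some $\beta<D$ in place of $D$. For $\beta=0$ this is Proposition 2(a). We prove it for $\beta'=\min(\beta+\frac12,D)$. Finitely many such steps give the lemma.

Fix $n$. By (G2) and (1),
$$\Big(\sum_{n_E=n}\langle V_se_E,u\rangle^2\Big)^{1/2}\le cs^{p/2}e^{-2s}\sum_{k\le n+p}\|\pi_ku\|\le ce^{s(w(n)-\beta-1)} .\tag{17}$$

First consider the components with $n_E=n$ and $[E]\ge\beta'$. For these, $h_E\ge\beta'-w(n)$. Integrating (14) forwards from $s_0$ bounds their joint $\ell^2$ norm by
$$ce^{s(w(n)-\beta')}\Big(1+\int_{s_0}^se^{\sigma(\beta'-\beta-1)}d\sigma\Big)\le ce^{s(w(n)-\beta')} .$$

There remain finitely many $E$ with $n_E=n$ and $[E]<\beta'$. By (8) and (17),
$$\partial_s\langle m_E,u\rangle=O(s^ce^{s([E]-\beta-1)}),$$
which is integrable. We claim that $\langle m_E,u\rangle\to0$. Let $\psi^j$ be the terms in the construction of $\Psi_E$. By (15), (1) and the hypothesis,
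$$\langle\psi^j,u\rangle=O(s^ce^{s([E]-\beta-3j/2)})\to0\qquad(j\ge1).$$
Since $\langle\Psi_E,u\rangle=0$, the claim follows from (16) with $J$ large. Integrating back from infinity gives $u_E=O(s^ce^{s(w(n)-\beta-1)})$, which is $O(e^{s(w(n)-\beta')})$. ∎

We have no control over the constants $c_{n,D}$. The next step uses only their finiteness.

Put $S=(3+p/\alpha)\log D$ and $S'=S+1/D$. Define $\nu\in(0,D)$ by
$$\nu+w(2S\nu)=D .\tag{18}$$
For $\alpha<1$ we have $\nu=(1-o(1))D$. For $\alpha=1$ we have $\nu\ge cD/\log D$.

**Proposition 6 (high frequency at small radius).** For all sufficiently large $D$, independently of $\Phi\neq0$, we have $\mathcal N(S,S')\ge\nu-2$.

*Proof.* Constants in this proof do not depend on $D$.

*Step 1: $u(S)$ has almost no low-energy part.* Let $K=\lceil w^{-1}(D)\rceil\le cD^{1/\alpha}$. For $s\ge S$ put
$$y(s)=\sum_{n\le K}e^{(s-S)(D-w(n))}\pi_nu(s),\qquad f(s)=\sum_{n\le K}e^{(s-S)(D-w(n))}\pi_nV_su(s).$$
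By Lemma 5, $y^*=\sup_{s\ge S}\|y(s)\|$ is finite. For $n_E\le K$, (14) becomes
$$y_E'=-\beta_Ey_E-f_E,\qquad \beta_E(s)=h_E(s)+w(n_E)-D .$$

The operator $V_s$ changes the chaos order by at most $p$. By (1), the exponential weight then changes by a factor of at most $e^{s/2}$. For $n>K$ the weight is at most $1$. So (G2) and Proposition 2(a) give
$$\|f(s)\|\le cK^{p/2}e^{-s}\big(y^*+\|u(S)\|\big).$$
Hence the numbers $I_E=\int_S^\infty|f_E|\,ds$ satisfy
$$\|I\|_{\ell^2}\le\delta\big(y^*+\|u(S)\|\big),\qquad\delta=cK^{p/2}e^{-S}=O(D^{-3}).$$

Each $\beta_E$ is non-increasing in $s$. This leaves two cases.

- If $\beta_E(s)\ge0$, then $\beta_E\ge0$ on $[S,s]$. Integrating forwards gives $|y_E(s)|\le|y_E(S)|+I_E$.
- If $\beta_E(s)<0$, then $\beta_E\le\beta_E(s)<0$ on $[s,\infty)$. As $y_E$ is bounded, integrating back from infinity gives $|y_E(s)|\le I_E$.

Thus $y^*\le\|u(S)\|+\|I\|_{\ell^2}$. Once $\delta\le\frac12$, it follows that $\|I\|_{\ell^2}\le4\delta\|u(S)\|$.

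If $h_E(S)<\nu$, then $n_E<2S\nu$. By (18), $n_E\le K$ and $\beta_E(S)<0$. The second case at $s=S$ gives
$$\Big(\sum_{h_E(S)<\nu}u_E(S)^2\Big)^{1/2}\le4\delta\|u(S)\| .\tag{19}$$

*Step 2: the evolution over $[S,S']$ is nearly free.* If $h_E(S)\ge\nu$, then $h_E\ge(S/S')\nu\ge\nu-1$ on $[S,S']$. With (19),
$$\|T_0(S,S')u(S)\|\le\big(e^{-(\nu-1)/D}+4\delta\big)\|u(S)\| .$$

Let $U$ be the interaction in this annulus, and let $q=8DS\ge2/(1-\sqrt{S/S'})$. Jensen's inequality and Lemma 1 give
$$\mathbb Ee^{-2qU}\le\sup_{\sigma\ge S}\int e^{-16SV_\sigma}d\gamma\le c .$$
By (6), (13) and (G1),
$$\|T(S,S')-T_0(S,S')\|\le\|e^{-U}-1\|_q\le c\|U\|_{2q}\le c(qS)^{p/2}e^{-2S}=O(D^{-3}).$$
For large $D$ we conclude that
$$\|u(S')\|\le\big(e^{-(\nu-1)/D}+D^{-2}\big)\|u(S)\|\le e^{-(\nu-2)/D}\|u(S)\| .\qquad∎$$

*Proof of Theorem 1.* Injectivity is part of Proposition 3. Fix $s>s_0$, and take $D$ so large that $S\ge s$. By (10) and Proposition 6,
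$$\mathcal N(s_0,s)\ge\frac{\nu-2-c_\eta}{1+\eta}.$$
This holds for every non-zero $\Phi$ with $\Pi_D\Phi=0$. Therefore
$$\|T(s_0,s)^*(1-\Pi_D)\|\le(r/R)^{(\nu-2-c_\eta)/(1+\eta)} .$$
Take adjoints, choose $\eta$ small and then $D$ large. This gives (3).

If $\Phi$ is orthogonal to all $\Psi_B(s_0)$, letting $D\to\infty$ gives $u(s)=0$. By Proposition 2(b), $\Phi=0$. So the range is dense. ∎

## 7. Proof of Theorem 2

**Parts (a) and (d).** Write $v_R$ for the vector of the product. The expansion in (a) is Parseval's identity for $\langle\Phi,v_R\rangle$. By Cauchy–Schwarz, the left side of (4) is at most
$$\|\Phi\|\,\|(1-\Pi_D)v_R\| .\tag{20}$$
Choose $r'=e^{-s'}$ with $\max_i|z_i|<r'<r$, and $\varepsilon>0$ with $(r'/R)^{1-\varepsilon}\le r/R$. Since $v_R=T(s_0,s')v_{r'}$, (3) gives (4). The one-point functions are the coordinates of $\Phi$ in an orthonormal basis, which gives (d).

**Part (c).** Write $\mathcal C^B_A(z)$ as an expectation, using (2) with $\rho$ small. Collect the factors that depend on the field outside $\mathbb D_{R'}(z_k)$. These are $O_B(s_0)(X(s_0))$, the insertions with $j>k$, and the exterior interaction. Their product is in $L^2$ by Hölder.

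By the Markov property, this product may be replaced by its conditional expectation given the field on $\partial\mathbb D_{R'}(z_k)$. That conditional expectation is the boundary weight of a state in $\mathbb D_{R'}(z_k)$. Part (a), applied to this state, is (c).

**Part (b).** Say that a family of random variables $Y_t$ has *order $a$* if, for all $k\ge0$, $2\le q<\infty$ and $\varepsilon>0$,
$$\|\pi_{\ge k}Y_t\|_q=O\big(e^{t(a-w(k)+\varepsilon)}\big)\qquad(t\to\infty).$$
Here $\pi_{\ge k}=1-\sum_{n<k}\pi_n$. The same bound then holds for $\pi_kY_t$.

**Lemma 7.**

(i) Orders add under products. They are preserved by conditioning on a set of linear functionals of $\phi$.

(ii) $\Psi_B(t)$ has order $[B]$. If $\Lambda_t\subset\mathbb D_{e^{-t}}$, then $e^{-U(\Lambda_t)}$ has order $0$.

(iii) If $f_t\in\mathcal H$ has order $a$, then for fixed $s$ the distance from $T(s,t)f_t$ to $\{O(s):O\in\mathcal F_D\}$ is $O(e^{t(a-D+\varepsilon)})$.

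*Proof.* (i) Such conditioning commutes with $\pi_{\ge k}$ and contracts $L^q$. For a product $YY'$, write $Y=\sum_{i\le k}Y_i$, with $Y_i=\pi_iY$ for $i<k$ and $Y_k=\pi_{\ge k}Y$. Do the same for $Y'$. Terms with $i+j<k$ are annihilated by $\pi_{\ge k}$. For the others, $w(i)+w(j)\ge w(k)$, and Hölder's inequality applies.

(ii) Use (16) with $J$ large. The term $\psi^j$ contributes to $\pi_{\ge k}$ only if $k\le n_B+jp$. In that case $w(k)\le w(n_B)+j/2$, so $d_B-2j\le[B]-w(k)$, as required.

For $e^{-U}$, use Taylor's formula in the same way. The term $U^j$ has degree at most $jp$ and norm $O(t^ce^{-2jt})$. The remainder is at most $|U|^{J+1}(1+e^{-U})$.

(iii) Let $\Phi$ be a unit vector orthogonal to the subspace, and let $u(t)=T(s,t)^*\Phi$. Choose $K$ with $w(K)\ge D$. By Lemma 5, with $s$ in place of $s_0$,
$$|\langle f_t,u(t)\rangle|\le\sum_{n<K}\|\pi_nf_t\|\|\pi_nu(t)\|+c\|\pi_{\ge K}f_t\|=O(e^{t(a-D+\varepsilon)}),$$
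uniformly in $\Phi$. ∎

Now put $\tau=e^{-t}$. In (2), take the points $\tau z_i$, outer radius $\tau$ and inner radii $\tau\rho$. By (i) and (ii), the resulting vector $v_\tau$ has order $[A]$. By (iii),
$$\|(1-\Pi_D)v_R\|=O(\tau^{D-[A]-\varepsilon}).$$
With (20), this bounds the remainder. Taking $D=[B]$ bounds $\mathcal C^B_A(\tau z)$. This completes the proof of Theorem 2. ∎

Lemma 7(iii) and Proposition 2(c) also show that every local field of finite order lies in $\mathcal F$. So $\mathcal F$ does not depend on the choices made in Section 5.

## 8. Proof of Theorem 3

**Part (a).** Let $P$ be complex, with leading coefficient of positive real part. Then $e^{-U(\Lambda)}$ is holomorphic in $P$ with values in every $L^q$, and $|T_Pf|\le T_{\operatorname{Re}P}|f|$. The $\psi^j$ are polynomials in the coefficients of $P$. Hence the construction of $\Psi_B$ and the bounds (15) and (16) hold locally uniformly in complex $P$.

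It follows that $\Psi_B(s)$, and the vectors (2) built from these fields, are holomorphic in $P$. For real $P$, the finite Gram matrices of the $\Psi_B(s_0)$ are positive definite by Proposition 3. So Gram–Schmidt in a fixed order of non-decreasing dimension preserves real analyticity.

**Part (b).** A dot denotes $\partial_g$. By orthonormality, the matrix
$$a^E_B=\langle O_E(s_0),\dot O_B(s_0)\rangle$$
is antisymmetric. Rotate each finite block of equal dimension by a $g$-dependent orthogonal matrix, chosen by solving a linear differential equation, so that $a^E_B=0$ whenever $[E]=[B]$.

Let $\rho=e^{-t}$ and $\Gamma^E_B(t)=\langle O_E(s_0),T(s_0,t)\dot O_B(t)\rangle$. Differentiating $O_B(s_0)=T(s_0,t)O_B(t)$ and using Lemma 4 gives
$$a^E_B=\Gamma^E_B(t)-M^E_B(\rho).\tag{21}$$

By Cauchy's formula and the locally uniform bounds above, $\dot O_B(t)$ has order $[B]$. Apply Lemma 7(iii), with $D$ the next dimension above $[B]$. For fixed $s\ge s_0$ we get
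$$T(s,t)\dot O_B(t)=\sum_{[E]\le[B]}\Gamma^E_B(t)\,O_E(s)+o(1)\qquad(t\to\infty).\tag{22}$$
The coefficients are identified by applying $T(s_0,s)$ and pairing with $O_E(s_0)$.

In particular, $\Gamma^E_B(t)\to0$ when $[E]>[B]$. By (21), the limit $M^E_B$ then exists. Using antisymmetry,
$$a^E_B=\begin{cases}-M^E_B,&[E]>[B],\\0,&[E]=[B],\\M^B_E,&[E]<[B].\end{cases}\tag{23}$$

Now differentiate $\mathcal C^B_A=\langle O_B(s_0),v_R\rangle$, using (2) with inner radius $\rho$. There are three contributions.

1. The derivative of $O_B(s_0)$ gives $\sum_Ea^E_B\,\mathcal C^E_A$. This is Parseval's identity, valid by Theorem 1, and the sum converges absolutely.
2. The derivative of the interaction gives $-\int_{\Lambda_\rho}\mathcal C^B_{\mathcal IA}(y,z)\,d^2y$, by Lemma 4.
3. The derivative of the $k$-th insertion replaces it by $\dot O_{A_k}(t)$. Integrate out the annuli around all the $z_i$ up to a fixed radius $e^{-s}$, and use (22). All other factors are then independent of $t$ and lie in every $L^q$. The contribution is $\sum_{[E]\le[A_k]}\Gamma^E_{A_k}(t)\,\mathcal C^B_{A(k\to E)}+o(1)$.

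Insert (21) and (23) and let $\rho\to0$. The result is (5). ∎

## Appendix. The usual measures are states

Let $\mu_m$ be the free field on the plane with covariance $K_0(m|z-z'|)$. Let $U_m$ be the usual $P(\phi)_2$ interaction relative to $\mu_m$, so that $U=U_m+\frac{m^2}{4\pi}\int{:}\phi^2{:}$ up to a constant.

**A1. Change of reference measure.** Choose the unit of length so that $s_0$ is large, depending only on $x=mR$. Then for every $\chi\in L^2(\mu_m)$ measurable outside $\mathbb D_R$, the measure $\chi\,e^{-U_m(\mathbb D_R)}d\mu_m$ defines a state.

*Proof.* By the Markov property we may take $\chi$ to be a function of $X=X(s_0)$. With Bessel functions evaluated at $x$, put
$$a_{\pm n}=\frac{xI_{n+1}}{4nI_n},\quad b_{\pm n}=\frac{xK_{n-1}}{4nK_n},\quad a_0=\frac{s_0xI_1}{2I_0},\quad b_0=\frac{s_0xK_1}{2K_0}-\frac12 .$$
Under $\mu_m$, the modes $X_{\pm n}$ have variance $2nI_nK_n$, and $X_0$ has variance $I_0K_0/s_0$. By the Wronskian identity, their joint density relative to $\gamma$ is proportional to $\exp(-\sum_j(a_j+b_j)X_j^2)$.

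Given $X$, the massive law inside the disc is the massless one weighted by $\exp(-\frac{m^2}{4\pi}\int{:}\phi^2{:})$. The normalising factor is proportional to $\exp(-\sum_j a_jX_j^2)$, as one sees by comparing the two classical actions. Hence the boundary weight is
$$\Phi=c\,\chi\exp\Big(-\sum_jb_jX_j^2\Big).$$
If $b_j\ge a_j$ for all $j$, then $\|\Phi\|\le c\|\chi\|_{L^2(\mu_m)}$. For $j\ne0$, this condition says $(I_nK_n)'\le0$, which holds because the covariance decreases with the mass. For $j=0$ it holds for large $s_0$, since $K_1/K_0>1>I_1/I_0$. ∎

**A2. Infinite volume.** Let $\mu$ be a limit point, as $\ell\to\infty$, of the $P(\phi)_2$ measures $\mu^\ell$ on tori $\mathbb T_\ell$ of side $\ell$. On every disc $\mathbb D$,
$$d\mu=\chi\,e^{-U_m(\mathbb D)}d\mu_m ,$$
where $\chi$ depends only on the boundary values and lies in every $L^q(\mu_m)$, $q<\infty$.

*Proof.* The argument is in the style of [FS]. Let $\mu_m^\ell$ be the free field on the torus, and $\chi_\ell$ the boundary weight of $\mu^\ell$ relative to it. Fix $b>1$. Tile the torus by $N$ equal squares, an even number in each direction, with side between $L$ and $2L$ and with $\mathbb D$ centred in one of them. We use three known estimates.

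- The chessboard estimate [FILS]: if $F\ge0$ is measurable in one square, then $\mu^\ell(F)\le\mu^\ell(\prod_iF_i)^{1/N}$, where the $F_i$ are its reflected copies.
- The stability bound [GRS, GJ]: $\int e^{-qU_m(\Lambda)}d\mu_m^\ell\le e^{c_q\ell^2}$ for $\Lambda\subset\mathbb T_\ell$. Also, the partition function $Z$ is at least $e^{-c\ell^2}$, by Jensen's inequality.
- The Gaussian Hölder inequality [CDP]: if the joint covariance of several Gaussian vectors is at most $b$ times its block-diagonal part, then $\mathbb E\prod_if_i\le\prod_i\|f_i\|_b$ for non-negative functions $f_i$ of the individual vectors.

The covariance decays exponentially. So the third estimate applies to the fields in the reflected discs $\mathbb D_i$ once $L$ is large, uniformly in $\ell$. For a function $f\ge0$ of the boundary values,
$$\int f\chi_\ell\,d\mu^\ell_m=\mu^\ell\big(fe^{U_m(\mathbb D)}\big)\le\Big[\frac1Z\int\prod_if_i\;e^{-U_m(\mathbb T_\ell\setminus\bigcup_i\mathbb D_i)}d\mu_m^\ell\Big]^{1/N}\le c\,\Big\|\prod_if_i\Big\|_b^{1/N}\le c\,\|f\|_{b^2}.$$
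As $b>1$ is arbitrary, $\chi_\ell$ is bounded in every $L^q(\mu_m^\ell)$ as $\ell\to\infty$.

On $\overline{\mathbb D}$, the measures $\mu_m^\ell$ and $\mu_m$ have the same conditional law given the boundary values. Their covariances differ by a smooth kernel that tends to zero. So their relative density is a boundary function, bounded in every $L^q$ for large $\ell$. Weak compactness in $L^q$ gives the claim, and also shows that limit points exist. ∎

To include spectators, apply A2 to a larger disc containing them and use Hölder's inequality. A composite spectator at $y$ removes the interaction in $\mathbb D_\rho(y)$ and contributes the factor $O(t)(X^y(t))\exp\big(\frac{m^2}{4\pi}\int_{\mathbb D_\rho(y)}{:}\phi^2{:}\big)$. For small $\rho$ this lies in any prescribed $L^q(\mu_m)$. So A1 applies, and Theorem 2 holds for the infinite-volume Schwinger functions.
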